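# Semiparametrically Efficient Moderate-Dimensional Inference on Quadratic Functionals

Claude

*Autonomous unpublished manuscript*

## Abstract

In linear regression with $p/n\to\tau\in(0,1)$, bias-corrected least squares gives root-$n$ confidence intervals for the signal strength, the error variance and the fraction of variance explained. We determine how accurately these parameters can be estimated when the coefficients, the covariance of the Gaussian design and the error law are all unknown. For every log-concave error law, and for many others, we find the exact local asymptotic minimax variance. It is governed by an effective noise level that solves one scalar equation.

A single estimator attains the bound. It applies the least squares formulas to pseudo-responses obtained from a convex fit. Its confidence intervals are valid without shape or smoothness assumptions on the errors, and are asymptotically shorter than those of least squares unless the errors are Gaussian. For weak signals, the efficiency gain in estimating the signal strength is the square of the classical one. The proofs rest on a central limit theorem for quadratic statistics of M-estimators and on a second-order leave-one-observation-out analysis of a posterior distribution.

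## 1 Introduction

Consider the linear model
$$Y_i=X_i^T\beta+\epsilon_i,\qquad i=1,\dots,n,\tag{1.1}$$
with $X_i\sim N(0,\Sigma)$ in $\mathbb R^p$ and $p/n\to\tau\in(0,1)$. The errors are i.i.d. with law $F$ and independent of the design. They have mean $m$, which serves as the intercept, variance $\sigma^2$ and fourth central moment $\nu_4$. None of $\beta,\Sigma,F$ is known, and no sparsity is assumed.

We study the signal strength $\eta=\beta^T\Sigma\beta$, the error variance $\sigma^2$ and the fraction of variance explained $\rho=\eta/(\eta+\sigma^2)$. To treat them together, let $\vartheta(\eta,\sigma^2)$ be a $C^1$ function on $(0,\infty)^2$ with nonvanishing gradient $(t_1,t_2)$.

Guo and Cheng [17] showed that bias-corrected ordinary least squares (OLS) estimators of these parameters are asymptotically normal. Under (1.1) their asymptotic variance is
$$V_{\rm OLS}=t_1^2(2\eta^2+4\eta\sigma^2)+t_2^2(\nu_4-\sigma^4)+\frac{2\tau}{1-\tau}(t_1-t_2)^2\sigma^4 .\tag{1.2}$$
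Can (1.2) be improved, and by how much? In fixed dimension, semiparametric theory gives the answer: one estimates the score of $F$ from the residuals and uses it in place of the square loss [10]. That argument fails when $\tau>0$. The vector $\beta$ cannot be estimated consistently, and residuals show $F$ only through a Gaussian blur.

Our main result answers the question. Let $J(x)$ be the Fisher information for location of $F*N(0,x)$. Define $x\in(0,\eta)$ and the *effective noise level* $\sigma_*^2$ by
$$\sigma_*^2=\frac1{J(x)}-x,\qquad \frac1x=\frac1\eta+\frac{1-\tau}{\tau\sigma_*^2}.\tag{1.3}$$
For a class of error laws that contains all log-concave laws, the optimal asymptotic variance is
$$V_*=t_1^2(2\eta^2+4\eta\sigma_*^2)+t_2^2\{\nu_4-\sigma^4+4x(\sigma^2-\sigma_*^2)\}+\frac{2\tau}{1-\tau}(t_1-t_2)^2\sigma_*^4 .\tag{1.4}$$
The result has three parts.

- Convex fits yield root-$n$ normal estimators of $(\eta,\sigma^2)$ with estimable variance, whether or not the loss matches $F$ (Theorem 1).
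- No estimator has local minimax risk below that of $N(0,V_*)$ (Theorem 2).
- A data-driven choice of fit attains $V_*$. It also improves strictly on (1.2) for $\eta$, $\sigma^2$ and $\rho$ at non-Gaussian laws outside the class (Theorem 3).

**Related Works.** Root-$n$ inference for these parameters was developed in [12, 13, 18] for known or structured $\Sigma$, and in [17] for unknown $\Sigma$. The optimality theorem of [17] concerns the rate for $\|\beta\|^2$. Heteroskedasticity is treated in [19], debiased regularized estimators in [26], and generalized linear models in [11]. Rates for $p>n$ are studied in [20, 21, 29]. We know of no earlier determination of the optimal variance for these functionals under an unknown error law.

The first-order theory of M-estimation in this regime is developed in [14, 15]. Our optimal loss is the one found in [5] for estimating $\beta$, combined with a quadratic penalty; its relation to Bayes estimation is explained in [1, 4]. The derivative formulas, the observable trace corrections and the idea of tuning by an estimated criterion come from [6, 8]. Normal limits for Stein-type variables were used for linear functionals in [9], and our uniqueness argument is a variant of the convexity argument in [7]. The pseudo-responses use the divergence-free principle of [22, 24]. The lower bound extends the cavity method for log-concave measures [3, 25, 27] to the fluctuations that determine the information.

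Section 2 constructs the estimators, Section 3 establishes efficiency, and Section 4 gives applications. All proofs are in the Appendix.

**Notation.** Write $\bar\tau=1-\tau$, $k=\bar\tau/\tau$, $k_n=(n-p)/p$, $d=t_1-t_2$ and $\epsilon_0=\epsilon-m$. The design matrix is $X$, and $H$ is the projection onto its column space. Scalar functions act on vectors coordinatewise. We use $\|\cdot\|$ for Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, and $\mathcal W_q$ for the Wasserstein distance. The variable $G$ is standard normal, and $C,c_0$ are positive constants that do not depend on $n$.

## 2 Statistical Inference from Pseudo-Responses

The parameters may vary with $n$. Symbols without a subscript denote their limits.

**Condition A.**

- A1. The $X_i$ are i.i.d. $N(0,\Sigma_n)$ with $\Sigma_n$ positive definite, and $p/n\to\tau\in(0,1)$.
- A2. The errors are i.i.d. $F_n$ and independent of $X$. The $F_n$ have bounded eighth moments and converge weakly to a law $F$ with $\nu_4>\sigma^4$.
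- A3. $\eta_n=\beta^T\Sigma_n\beta\to\eta\in(0,\infty)$.

A *working pair* $(\psi,\lambda)$ consists of $\lambda\ge0$ and a $C^2$ function $\psi$ with $\psi',\psi''$ bounded and $\inf\psi'+\lambda>0$. Let $\hat z=X\hat b$, where $\hat b$ solves
$$X^Tg=0,\qquad g=\psi(\hat\epsilon)-\lambda\hat z,\qquad \hat\epsilon=Y-\hat z .\tag{2.1}$$
This is a strongly convex M-estimation problem with penalty $\lambda\|Xb\|^2/2$. Put
$$D=\mathrm{diag}\{\psi'(\hat\epsilon_i)+\lambda\},\quad \Gamma=X^TDX,\quad P=X\Gamma^{-1}X^T,$$
$$\hat v=\frac{\mathrm{tr}P}{n-p},\qquad\hat\mu=1-\lambda k_n\hat v,\qquad\hat c=\frac{\hat\mu}{1+\lambda\hat v}.$$
The *pseudo-responses* are
$$Y^*=(\hat z+k_n\hat v\,g)/\hat\mu .$$
With $S=H-(I-H)/k_n$, $W=\hat cSY^*$ and $\hat m=n^{-1}\sum_i(Y_i-W_i)$, define
$$\hat\eta=\frac{Y^{*T}SY^*}n,\qquad \hat\sigma^2=\frac{\|Y\|^2-2W^T(Y-Y^*)}n-\hat\eta-\hat m^2 .\tag{2.2}$$
Thus $\hat\eta$ is the estimator of [17] computed from $Y^*$. If $\psi(t)=t$, then $Y^*=Y$.

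The limit is described by a scalar model. Let $z\sim N(0,\eta)$, $\epsilon\sim F$ and $G$ be independent, and let $Y=z+\epsilon$. Given $v>0$, $\mu\in\mathbb R$ and $\gamma\ge0$, define $\hat z$ by
$$\hat z-vg=\omega:=\mu z+\gamma G,\qquad g=\psi(\hat\epsilon)-\lambda\hat z,\qquad\hat\epsilon=Y-\hat z .$$
Set $D=\psi'(\hat\epsilon)+\lambda$ and $\theta=(1+vD)^{-1}$. We use the same letter for a vector and for its scalar counterpart.

**Lemma 1.** *Under Condition A, exactly one triple $(v,\mu,\gamma)$ satisfies*
$$E(zg)=E(\hat zg)=0,\qquad E\theta=\bar\tau,\tag{2.3}$$
*and it has $\mu=1-\lambda kv$. In probability, $\hat v\to v$ and the empirical law of $(\epsilon_i,X_i^T\beta,\hat z_i)$ converges in $\mathcal W_2$ to the law of $(\epsilon,z,\hat z)$.*

Let $c=\mu/(1+\lambda v)$. We require $c>0$, which holds whenever $\inf\psi'>0$. Define
$$Y^*=\frac{\hat z+kvg}\mu,\qquad\xi=Y^*-z,\qquad\zeta=\epsilon_0-\xi,\qquad s=\frac{E\xi^2}k,$$
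$$\alpha_1=2t_1\xi+2(1-c)t_2\zeta,\qquad\alpha_2=d\xi-2ct_2\zeta,$$
$$\Delta=(d+ct_2)\{cs-(1-c)\eta\}-c^2t_2E(\xi\zeta)/k,$$
and
$$V(\psi,\lambda)=2t_1^2\eta^2+t_2^2(\nu_4-\sigma^4)+\eta E\alpha_1^2+sE\alpha_2^2+\frac{\{E(\alpha_2\xi)\}^2}k+\frac{4k\,\mathrm{Var}(\theta)\,\Delta^2}{c^2E\{\theta(1-\theta)\}} .\tag{2.4}$$

The plug-in estimator $\hat V$ of (2.4) uses $\hat\eta,\hat\sigma^2,\hat c,k_n$ and the values $(1+\hat vD_i)^{-1}$ for $\theta$. It estimates $\nu_4$ by $n^{-1}\sum_i(Y_i-\bar Y)^4-3\hat\eta^2-6\hat\eta\hat\sigma^2$. With $\hat\zeta=Y-\hat m\mathbf 1-Y^*$, it estimates $E\xi^2$, $E(\xi\zeta)$ and $E\zeta^2$ by
$$\frac{Y^{*T}(I-H)Y^*}{n-p},\qquad\frac{Y^{*T}(I-H)\hat\zeta}{n-p},\qquad\frac{\|\hat\zeta\|^2}n .$$

**Theorem 1.** *Assume Condition A, and let $(\psi,\lambda)$ be a working pair with $c>0$. Then*
$$\sqrt n\{\vartheta(\hat\eta,\hat\sigma^2)-\vartheta(\eta_n,\sigma_n^2)\}\xrightarrow{\mathcal D}N\big(0,V(\psi,\lambda)\big),\qquad\hat V\xrightarrow{\mathcal P}V(\psi,\lambda).$$

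**Remark 1.** The limit is centered for every $F$, and $F_n$ may approach $F$ arbitrarily slowly. A mismatch between the loss and the error law therefore affects only the variance. This is why efficiency is possible without estimating $F$ at any particular rate.

**Remark 2.** The proof conditions on the errors. The conclusion for $\hat\eta$ holds for any error vector that is independent of $X$ and whose empirical law converges in $\mathcal W_2$. Its coordinates may be dependent and have unequal variances.

## 3 Semiparametric Efficiency

**Condition B.** $F$ has a density $f$ such that $f(t)e^{-lt^2/2}$ is log-concave for some $0\le l<\tau/\eta$.

Every log-concave density satisfies Condition B for all $\eta$, including the logistic, Laplace, exponential and uniform densities. Student's $t_\nu$ satisfies it when $\eta<8\nu\tau/(\nu+1)$.

**Lemma 2.** *Under Conditions A and B, (1.3) has a unique solution $x\in(0,\eta)$. It satisfies $0<\sigma_*^2\le\sigma^2$, with equality if and only if $F$ is Gaussian. Let $\Psi=-\{\log(f*N(0,x))\}'$, and define*
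$$\psi_*\big(t-x\Psi(t)\big)=\Psi(t),\qquad\lambda_*=\tau/\eta .$$
*For this pair, (2.3) has a solution at which $c>0$ and (2.4) equals $V_*$.*

Let $\mathcal N_\delta$ be the set of $(\Sigma',\beta',F')$ with $|\beta'^T\Sigma'\beta'-\eta|+\mathcal W_8(F',F)<\delta$, and let $\vartheta'$ be the value of the target at such a point. Let $L$ be bounded, continuous, even and nondecreasing on $[0,\infty)$.

**Theorem 2.** *Suppose $(\tau,\eta,F)$ is as in Conditions A and B. With the infimum taken over all estimators,*
$$\lim_{\delta\to0}\liminf_{n\to\infty}\inf_{T_n}\sup_{\mathcal N_\delta}E\,L\big(\sqrt n(T_n-\vartheta')\big)\ge E\,L(V_*^{1/2}G).$$
*This remains true if the spectrum of $\Sigma'$ is restricted to $[1-\tau-\delta,1]$.*

We next construct one estimator that attains the bound at every such $(\eta,F)$. Consider the working pairs whose $\psi'$ is constant outside a compact set, with distance
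$$|\lambda-\tilde\lambda|+|\psi(0)-\tilde\psi(0)|+\|\psi'-\tilde\psi'\|_\infty .$$
Fix a dense sequence $(\psi_j,\lambda_j)$ that starts with $(\mathrm{id},0)$. Given an integer $M$, draw $j\le M$ with probability proportional to
$$(\hat c_j)_+\exp(-M\hat V_j).\tag{3.1}$$
An index gets weight zero if its estimates are undefined or $\hat V_j\le0$. If all weights vanish, the output is arbitrary. Write $\hat\vartheta_M$ and $\hat V_{(M)}$ for the selected estimate and its variance estimate.

**Theorem 3.** *There is a sequence $M_n\to\infty$, depending only on $\vartheta$ and the dimensions, such that the following hold under Condition A.*

*(a) $(n/\hat V_{(M_n)})^{1/2}\{\hat\vartheta_{M_n}-\vartheta(\eta_n,\sigma_n^2)\}\xrightarrow{\mathcal D}N(0,1)$.*

*(b) $\hat V_{(M_n)}\le V_0+o_P(1)$ for a constant $V_0\le V_{\rm OLS}$. If $F$ is not Gaussian and $t_1t_2\le0$, then $V_0<V_{\rm OLS}$.*

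*(c) If Condition B also holds, then $V_0\le V_*$ and*
$$\lim_{\delta\to0}\limsup_{n\to\infty}\sup_{\mathcal N_\delta}E\,L\big(\sqrt n(\hat\vartheta_{M_n}-\vartheta')\big)=E\,L(V_*^{1/2}G).$$

**Remark 3.** Unlike [17], we assume a Gaussian design, and we do not treat $\|\beta\|^2$ for general $\Sigma$. Outside Condition B we prove validity and strict improvement, but not optimality. The growth of $M_n$ comes from a compactness argument and is not explicit.

## 4 Applications

Each of the three parameters below has $t_1t_2\le0$. The interval $\hat\vartheta_{M_n}\pm\Phi^{-1}(1-\alpha/2)(\hat V_{(M_n)}/n)^{1/2}$ has asymptotic coverage $1-\alpha$. It is asymptotically shorter than the OLS interval unless $F$ is Gaussian. The formulas in this section assume Condition B.

### 4.1 Inference for $\eta$

The optimal variance is
$$V_*=2\eta^2+4\eta\sigma_*^2+\frac{2\tau}{1-\tau}\sigma_*^4,$$
which is the OLS variance with $\sigma_*^2$ in place of $\sigma^2$. Let $I(F)=J(0+)\in(0,\infty]$ be the Fisher information of $F$. As $\tau\to0$, we have $x\to0$ and $\sigma_*^2\to1/I(F)$, and the classical bound is recovered. As $\eta\to0$ with $\tau$ fixed, again $x\to0$, and
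$$V_{\rm OLS}/V_*\to\{\sigma^2I(F)\}^2 .$$
In fixed dimension the corresponding ratio is $\sigma^2I(F)$. The limiting gain is a factor of four for Laplace errors and is unbounded for uniform errors.

### 4.2 Inference for $\sigma^2$

Here
$$V_*=\nu_4-\sigma^4+4x(\sigma^2-\sigma_*^2)+\frac{2\tau}{1-\tau}\sigma_*^4 .$$
Since $x<\sigma_*^2/k$,
$$V_{\rm OLS}-V_*\ge\frac{2\tau}{1-\tau}(\sigma^2-\sigma_*^2)^2 .$$
In fixed dimension the residual mean square is semiparametrically efficient for every error law. When $\tau>0$, it is efficient only for Gaussian errors.

### 4.3 Inference for $\rho$

Take $(t_1,t_2)=(\sigma^2,-\eta)/(\eta+\sigma^2)^2$ in (1.4). For Gaussian errors,
$$V_*=V_{\rm OLS}=4\rho(1-\rho)^2+\frac{2\tau}{1-\tau}(1-\rho)^2 .$$
The adjusted $R^2$ studied in [17] is then asymptotically minimax, including the constant. For non-Gaussian errors it is not.

## Appendix

### A.1 Gaussian calculus for the fit

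The estimators depend on $X$ only through its column space, so we take $\Sigma_n=I$ and write $z=X\beta$. In Sections A.1 and A.2 we condition on the errors. By passing to subsequences, we may treat them as deterministic, with empirical law converging to $F$ in $\mathcal W_2$.

For a $C^1$ field $\mathbf f:\mathbb R^{n\times p}\to\mathbb R^{n\times p}$, put $\delta(\mathbf f)=\mathrm{tr}(X^T\mathbf f)-\mathrm{tr}\nabla\mathbf f$. Gaussian integration by parts gives the standard bound
$$E\delta(\mathbf f)^2\le E\|\mathbf f\|_F^2+E\|\nabla\mathbf f\|_F^2 .\tag{A.1}$$

**Lemma A.1.** *Suppose $\|\mathbf f\|_F^2+\|\nabla\mathbf f\|_F^2\le Cn$ and $\|\nabla\mathbf f\|\le C$. If $V_n=n^{-1}[\|\mathbf f\|_F^2+\mathrm{tr}\{(\nabla\mathbf f)^2\}]$ converges in probability to a constant $V$, then $n^{-1/2}\delta(\mathbf f)\xrightarrow{\mathcal D}N(0,V)$.*

*Proof:* For fixed $t$ and large $n$, the map $X\mapsto X-tn^{-1/2}\mathbf f$ is a diffeomorphism. Change variables as in [23] and expand the logarithm of the Jacobian determinant. This gives
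$$1=E\exp\{tn^{-1/2}\delta(\mathbf f)-t^2V_n/2+O(n^{-1/2})\},$$
with a uniform remainder. Since $V_n$ is bounded, all exponential moments of $n^{-1/2}\delta(\mathbf f)$ are bounded. We may therefore replace $V_n$ by $V$, and the moment generating functions converge. ∎

All bounds below refer to the set on which the singular values of $X/\sqrt n$ lie in $[c_0,1/c_0]$. For small $c_0$, those of $X/\sqrt n$ and of its submatrices with $n-1$ rows lie in $[2c_0,1/(2c_0)]$ outside an exponentially unlikely event. When applying (A.1) or Lemma A.1, we multiply the field by a smooth cutoff between these two ranges, with gradient $O(n^{-1/2})$. This preserves the required bounds, and with probability tending to one it leaves $\delta(\mathbf f)$ unchanged.

Strong convexity gives $\|\hat z\|+\|g\|\le C\sqrt n$, $\|\hat b\|\le C$ and $\|\Gamma^{-1}\|\le C/n$. Put $v_n=\mathrm{tr}\,\Gamma^{-1}$, which is bounded above and below. Let $\mathbf B=(\beta,\hat b)$ and $\mathbf C=\mathbf B^T\mathbf B$. The gradient of $g_i$ in $(z_i,\hat z_i)$ is $\nabla g_i=(\psi'(\hat\epsilon_i),-D_i)^T$. Differentiating (2.1),
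$$\Gamma\,d\hat b=dX^Tg+\sum_iX_i\nabla g_i^T\mathbf B^TdX_i .\tag{A.2}$$
In particular, $\sqrt n\|d\hat b\|+\|d\hat z\|\le C\|dX\|_F$.

**Lemma A.2.** *Let $h$ be bounded and Lipschitz with $\inf h>0$, and let $|\kappa|$ be small. Put $\tilde\Gamma=X^T\mathrm{diag}\{h(\hat\epsilon_i)\}X+n\kappa I$ and $\tilde v=\mathrm{tr}\,\tilde\Gamma^{-1}$. Then*
$$\frac1n\sum_i\Big|X_i^T\tilde\Gamma^{-1}X_i-\frac{\tilde v}{1+\tilde vh(\hat\epsilon_i)}\Big|\xrightarrow{\mathcal P}0 .$$
*Moreover, the empirical laws of $\hat z_i^2$ are uniformly integrable in probability.*

*Proof:* Let $\hat b_{(i)}$ be the fit without observation $i$, and let $g_{(i)}$ be $g_i$ evaluated at $\hat b_{(i)}$. Strong convexity of the two objectives gives
$$\|\hat b-\hat b_{(i)}\|\le Cn^{-1/2}\min(|g_i|,|g_{(i)}|).$$
Hence $|\hat z_i|\le C(1+|Y_i|+|X_i^T\hat b_{(i)}|)$. The last variable is conditionally Gaussian with bounded variance, which proves the second claim.

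Delete term $i$ from $\tilde\Gamma$ to get $\Gamma_i$. Let $\Gamma_{(i)}$ be the same matrix with weights computed from $\hat b_{(i)}$; it is independent of $X_i$. The two weight vectors differ by at most $C|g_i|$ in Euclidean norm. By the resolvent identity and Cauchy–Schwarz,
$$|X_i^T(\Gamma_i^{-1}-\Gamma_{(i)}^{-1})X_i|\le C|g_i|\max_{j\ne i}|X_j^T\Gamma_{(i)}^{-1}X_i|,\qquad|\mathrm{tr}\,\Gamma_{(i)}^{-1}-\tilde v|\le\frac{C(1+|g_i|)}{\sqrt n}.$$
By Gaussian tail bounds, the maximum and $X_i^T\Gamma_{(i)}^{-1}X_i-\mathrm{tr}\,\Gamma_{(i)}^{-1}$ are $O_P(\sqrt{\log n/n})$, uniformly in $i$. The Sherman–Morrison formula completes the proof. ∎

Centering the estimators requires a sharper form of two trace identities.

**Lemma A.3.** *For $j=0,1$, $\mathrm{tr}(D^jP)=v_n\,\mathrm{tr}\{D^j(I-PD)\}+O_P(1)$. Consequently,*
$$\hat v=v_n+O_P(1/n),\qquad\mathrm{tr}\{D(I-PD)\}=p/\hat v+O_P(1).$$

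*Proof:* Take $\mathbf f=D^jX\Gamma^{-1}$, so that $\mathrm{tr}(X^T\mathbf f)=\mathrm{tr}(D^jP)$ and $\|\mathbf f\|_F\le C$. We have
$$d\mathbf f=D^j(I-PD)\,dX\,\Gamma^{-1}-D^jX\Gamma^{-1}dX^TDX\Gamma^{-1}+(jI-D^jP)\,dD\,X\Gamma^{-1}.$$
As maps of $dX$, the first two terms have norm $O(1/n)$. Their traces are $v_n\mathrm{tr}\{D^j(I-PD)\}$ and $O(1)$.

The third term has rank at most $n$ and norm $O(n^{-1/2})$. It equals $U\,\mathrm{diag}(d\hat\epsilon)X\Gamma^{-1}$ with $\|U\|\le C$. By (A.2), $d\hat\epsilon$ is the sum of $-X\Gamma^{-1}dX^Tg$ and two terms of the form $U'dX\,b$ with $\|U'\|,\|b\|\le C$. Their contributions to the trace are
$$-\mathrm{tr}\{X\Gamma^{-2}X^T\mathrm{diag}(U^Tg)\}\quad\text{and}\quad\mathrm{tr}\{U'U\,\mathrm{diag}(X\Gamma^{-1}b)\},$$
both of which are $O(1)$. Finally, $\|\nabla\mathbf f\|_F\le C$, so $\delta(\mathbf f)=O_P(1)$ by (A.1). ∎

Now let $a=(a_1,a_2)^T$ be a function of $(\epsilon,z,\hat z)$ with linear growth and a bounded continuous Jacobian $\mathbf A$ in $(z,\hat z)$. With $\mathbf e=(0,1)^T$, set
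$$\mathbf f=a_1\beta^T+a_2\hat b^T,\qquad\tilde{\mathbf A}_i=\mathbf A_i(I+P_{ii}\mathbf e\nabla g_i^T),$$
$$w_i=\nabla g_i^T\mathbf C\mathbf A_i\mathbf e,\qquad\mathbf N=(a_2^Tg)I+X^T\mathrm{diag}(w_i)X .$$

**Lemma A.4.** *This field satisfies the norm bounds of Lemma A.1, and*
$$\delta(\mathbf f)=a_1^Tz+a_2^T(\hat z-v_ng)-\sum_i\mathrm{tr}(\mathbf C\tilde{\mathbf A}_i)+O(1),\tag{A.3}$$
$$\mathrm{tr}\{(\nabla\mathbf f)^2\}=\sum_i\big[\mathrm{tr}\{(\mathbf C\tilde{\mathbf A}_i)^2\}-P_{ii}^2w_i^2\big]+\mathrm{tr}\{(\Gamma^{-1}\mathbf N)^2\}+O(1).\tag{A.4}$$

*Proof:* By (A.2), $d\mathbf f$ is a bounded linear function of
$$\mathcal J(dX)=(dX\,\mathbf B,\ n^{-1/2}dX^Tg)\in\mathbb R^{2n+p}.$$
This gives the norm bounds. It also shows that powers of $\nabla\mathbf f$ have the same traces as powers of the map $\mathcal J(dX)\mapsto\mathcal J(d\mathbf f)$.

Write $E_i=\mathbf B^TdX_i$. Up to terms of rank at most four and bounded norm, this map has output
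$$\Big(\big\{\mathbf C\mathbf A_i(E_i+\mathbf eX_i^Td\hat b)\big\}_{i\le n},\ \ n^{-1/2}(a_2^Tg)\,d\hat b\Big).$$
It is the block diagonal map $\bigoplus_i\mathbf C\mathbf A_i$ plus a map that factors through $d\hat b$. Substitution in (A.2) shows that its trace is $\sum_i\mathrm{tr}(\mathbf C\mathbf A_i)+\mathrm{tr}(\Gamma^{-1}\mathbf N)$. The trace of its square is
$$\sum_i\big[\mathrm{tr}\{(\mathbf C\mathbf A_i)^2\}+2P_{ii}\nabla g_i^T(\mathbf C\mathbf A_i)^2\mathbf e\big]+\mathrm{tr}\{(\Gamma^{-1}\mathbf N)^2\}.$$
These expressions give (A.3) and (A.4). ∎

### A.2 Proofs of Lemma 1 and Theorem 1

**Proof of Lemma 1:** By Lemma A.2, the empirical law of $(\epsilon_i,z_i,\hat z_i)$ is tight in $\mathcal W_2$, jointly with $(\mathbf C,v_n)$. Take a subsequential limit in distribution, and put $\omega=\hat z-vg$. The Jacobian of $(z,\hat z)$ with respect to $(z,\omega)$ is $I+v\theta\mathbf e\nabla g^T$.

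Divide (A.3) by $n$ and use (A.1) and Lemma A.2. Doing so for a countable dense family of compactly supported test functions shows that, almost surely, the limit law satisfies
$$E(a_1z+a_2\omega)=E\,\mathrm{tr}\{\mathbf C\,\partial a/\partial(z,\omega)\}$$
for all of them. By Stein's characterization, $(z,\omega)$ is $N(0,\mathbf C)$ and independent of $\epsilon$. Equations (2.3) follow from $X^Tg=0$ and $\mathrm{tr}(DP)=p$.

For any solution of (2.3), integration by parts in $G$ gives
$$E(Gg)=-\gamma\tau/v,\qquad v^2Eg^2=\tau\gamma^2 .\tag{A.5}$$
Integration by parts in $z$ gives $\mu=E(\theta\psi')/E(\theta D)=1-\lambda kv$.

Take a second solution, marked by tildes and built from the same $(\epsilon,z,G)$. By (A.5) and Cauchy–Schwarz, $E(\hat z\tilde g)=-\gamma\tilde\gamma\tau/\tilde v+vE(g\tilde g)\le0$. The same holds with the roles exchanged. Hence
$$E\{(\hat z-\tilde{\hat z})(g-\tilde g)\}\ge0 .\tag{A.6}$$
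But $g$ is strictly decreasing in $\hat z$, so $\hat z=\tilde{\hat z}$. Then $E\theta=\bar\tau$ determines $v$, and $\omega$ determines $(\mu,\gamma)$. All subsequential limits therefore agree. Lemma A.3 gives $\hat v\to v$. ∎

We record some consequences for $c>0$. Put
$$N=\gamma G/\mu,\qquad\Omega=z+N,\qquad W=c\Omega,\qquad u=W-z,\qquad R=Y-W=\epsilon-u .$$
With $\nu=v/(1+\lambda v)$, the definitions give
$$R=\hat\epsilon+\nu\psi(\hat\epsilon),\qquad\xi=u+(\nu+kv/\mu)\psi(\hat\epsilon),\qquad vg=\tau\mu(\xi-N).\tag{A.7}$$
Thus $\xi$ is a function of $(\epsilon,u)$. Write $\xi'=\partial_u\xi$ and $\chi=E\xi'^2$. Since $\theta=\partial\hat z/\partial\omega=\bar\tau+\tau c\xi'$,
$$E\xi'=0,\qquad\mathrm{Var}(\theta)=\tau^2c^2\chi,\qquad E\{\theta(1-\theta)\}=\tau^2(k-c^2\chi).\tag{A.8}$$
It follows that $\xi$ and $\zeta$ are orthogonal to $z$ and $N$. By (A.5), $EN^2=s$.

**Proof of Theorem 1:** *Step 1: linearization.* Define the vectors $\xi=Y^*-z$, $\zeta=\epsilon-\bar\epsilon\mathbf 1-\xi$ and $u=W-z$, and
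$$N=S\xi=(\hat z-\hat vg)/\hat\mu-z .$$
Then $u=(\hat c-1)z+\hat cN$. Let $s_\epsilon^2$ be the empirical variance of the errors. Since $Sz=z$, (2.2) becomes
$$n\hat\eta=\|z\|^2+2\xi^Tz+\xi^TN,\qquad n\hat\sigma^2=ns_\epsilon^2-2\zeta^Tu-\xi^TN-n\bar u^2 .\tag{A.9}$$

For $\varphi\in\{1,\epsilon,z,\hat z,g\}$, let $\mathrm{df}(\varphi)=\sum_i(\nabla\varphi_i+P_{ii}\,\partial_{\hat z}\varphi_i\nabla g_i)$. By (A.3) and Lemma A.3,
$$\big(\varphi^Tz,\ \varphi^T(\hat z-\hat vg)\big)=\big(\delta(\varphi\beta^T),\ \delta(\varphi\hat b^T)\big)+\mathrm{df}(\varphi)^T\mathbf C+O_P(1).$$
Here $\mathrm{df}(1)=\mathrm{df}(\epsilon)=0$ and
$$\mathrm{df}(z)=(n,0),\qquad\mathrm{df}(\hat z)=(p\hat\mu,\,n-p),\qquad\mathrm{df}(g)=(p/\hat v)(\hat\mu,-1)+O_P(1).$$
In the linear combinations that define $\xi$ and $\zeta$, the df terms cancel up to $O_P(1)$. Each $\delta(\cdot)$ is $O_P(\sqrt n)$, so the random coefficients of these combinations may be replaced by their limits. Also $n\bar u^2=O_P(1)$ and $\|z\|^2-n\eta_n=\delta(z\beta^T)$. Hence
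$$n\{t_1(\hat\eta-\eta_n)+t_2(\hat\sigma^2-s_\epsilon^2)\}=\delta(\mathbf f)+o_P(\sqrt n),$$
$$\mathbf f=(t_1z+\alpha_1)\beta^T+\alpha_2(\hat b/\mu-\beta)^T .$$

*Step 2: the limiting variance.* In (A.4), we may replace $\mathbf C$ and $a_2^Tg/n$ by their limits. Call the latter limit $\alpha$. Then $w_i$ is a bounded Lipschitz function of $\hat\epsilon_i$. Lemma A.2 applied to $\Gamma+\kappa\mathbf N$ gives
$$\frac1n\mathrm{tr}\{(\Gamma+\kappa\mathbf N)^{-1}\mathbf N\}\xrightarrow{\mathcal P}\alpha v_\kappa+E\frac{v_\kappa w}{1+v_\kappa(D+\kappa w)},$$
where $v_\kappa$ is the solution near $v$ of
$$E\{1+v_\kappa(D+\kappa w)\}^{-1}=\bar\tau+\kappa\alpha v_\kappa .$$
Second derivatives in $\kappa$ are bounded, so the first derivatives at zero also converge:
$$\frac1n\mathrm{tr}\{(\Gamma^{-1}\mathbf N)^2\}\xrightarrow{\mathcal P}v^2E(\theta^2w^2)+\frac{v^2\{\al+E(\theta^2w)\}^2}{E\{\theta(1-\theta)\}}\Bigg|_{\al=\alpha}.$$
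Let $\tilde\nabla$ denote differentiation in $(z,\omega)$. Then $\tilde\nabla g=\theta\nabla g$ and $\partial_\omega a=\theta\mathbf A\mathbf e$. Lemma A.1 now applies, with variance
$$E(a^T\mathbf Ca)+E\,\mathrm{tr}\{(\mathbf C\tilde\nabla a)^2\}+\frac{v^2\{E(a_2g)+E(\tilde\nabla g^T\mathbf C\,\partial_\omega a)\}^2}{E\{\theta(1-\theta)\}} .\tag{A.10}$$

Change coordinates to $(z,N)$, whose covariance is $\mathrm{diag}(\eta,s)$. The field then has components $(t_1z+\alpha_1,\alpha_2)$. At fixed $\epsilon$, their coefficients of $\xi$ are $2(d+ct_2)$ and $d+2ct_2$. Put
$$\pi=-2(d+ct_2)(1-c)\eta+(d+2ct_2)cs,\qquad\pi_0=E(\alpha_2\xi).$$
By (A.7) and (A.8), the three terms of (A.10) are
$$t_1^2\eta^2+\eta E\alpha_1^2+sE\alpha_2^2,\qquad t_1^2\eta^2+\chi\pi^2,\qquad\frac{(\pi_0+c\chi\pi)^2}{k-c^2\chi}.$$
Moreover,
$$\chi\pi^2+\frac{(\pi_0+c\chi\pi)^2}{k-c^2\chi}=\frac{\pi_0^2}k+\frac{k\chi}{k-c^2\chi}\Big(\pi+\frac{c\pi_0}k\Big)^2,\qquad\pi+\frac{c\pi_0}k=2\Delta .$$
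So (A.10) equals $V(\psi,\lambda)-t_2^2(\nu_4-\sigma^4)$.

*Step 3: conclusion.* This limit holds conditionally on the errors, while $\sqrt n(s_\epsilon^2-\sigma_n^2)\xrightarrow{\mathcal D}N(0,\nu_4-\sigma^4)$. The two limits are therefore independent, and the delta method gives the first claim.

Consistency of $\hat V$ follows from Lemma 1, the orthogonality noted after (A.8), and the identities
$$\frac{(I-H)Y^*}{n-p}=\frac{\xi-N}n,\qquad E(Y-m)^4=3\eta^2+6\eta\sigma^2+\nu_4 .\qquad∎$$

### A.3 Proofs of Lemma 2 and Theorem 3

**Proof of Lemma 2:** Write $\lambda=\tau/\eta$. For $x\in(0,\eta]$, let $R=\epsilon+\sqrt xG$ and $\Lambda=\mathrm{Var}(\epsilon\mid R)$. We use the Gaussian channel identities [16]
$$E(\epsilon\mid R)=R-x\Psi(R),\quad1-x\Psi'=\Lambda/x,\quad E\Lambda=x-x^2J(x),\quad\frac{d\,E\Lambda}{d(1/x)}=-E\Lambda^2 .$$
Define $v$ by $1/v=1/x-\lambda$. Then (1.3) is equivalent to
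$$E\Lambda/v=\{1-xJ(x)\}(1-\lambda x)=\bar\tau .\tag{A.11}$$
The Brascamp–Lieb inequality gives $0<\Lambda\le(1/x-l)^{-1}<v$. So the left side of (A.11) has derivative $E(\Lambda-\Lambda^2/v)>0$ in $1/x$. It is smaller than $\bar\tau$ at $x=\eta$. It tends to one as $x\to0$, because $E\Lambda/x\to1$ for every absolutely continuous law [30]. This proves existence and uniqueness.

The claims on $\sigma_*^2$ follow from $xJ<1$ and $J\ge1/(\sigma^2+x)$. The latter is an equality exactly when $R$, and hence $F$, is Gaussian.

The function $\psi_*$ is smooth on an open interval, with $\psi_*'=1/\Lambda-1/x\ge-l$. Set $s=\sigma_*^2/k$ and $c=\eta/(\eta+s)$, so that $x=cs=(1-c)\eta$. Take $N=\sqrt sG$ and define $\Omega,W,u,R$ as before (A.7). Then $u\sim N(0,x)$, and $W,u,\epsilon$ are independent. Put
$$\hat z=E(z\mid Y,\Omega)=W+x\Psi(R).$$
Then $\psi_*(\hat\epsilon)=\Psi(R)$, $\omega=\hat z-vg=(v/s)\Omega$ and $\theta=\Lambda/v$. By (A.11), $E\theta=\bar\tau$ and
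$$E(\hat zg)=E(zg)=xJ-\lambda(\eta-E\Lambda)=0 .$$
Thus (2.3) holds with $\mu=v/s$.

By (A.7), $\xi=u+\Psi(R)/J$ and $\zeta=R-m-\Psi(R)/J$. Since $E(u\mid R)=-x\Psi(R)$ and $E\{(R-m)\Psi(R)\}=1$,
$$E\xi^2=\sigma_*^2,\qquad E(\xi\zeta)=0,\qquad E\zeta^2=\sigma^2-\sigma_*^2 .$$
Hence $\Delta=0$. Using $(1-c)^2\eta+c^2s=x$, we see that (2.4) reduces to (1.4). ∎

**Lemma A.5.** *Let $(\psi,\lambda)$ be a working pair with $c>0$, or the pair of Lemma 2. Let the working pairs $(\psi_j,\lambda_j)$ satisfy $\lambda_j\to\lambda$ and $\psi_j'+\lambda_j\ge c_0$. Suppose $\psi_j'\to\psi'$ locally uniformly on the domain of $\psi$, and $\psi_j(\hat\epsilon)\to\psi(\hat\epsilon)$ in $L^2$. Then the scalar solutions converge in $L^2$, and $V(\psi_j,\lambda_j)\to V(\psi,\lambda)$.*

*Proof:* Inequality (A.6) does not require the two solutions to use the same pair. Together with monotonicity it gives
$$c_0\|\hat z_j-\hat z\|_{L^2}\le\|\psi_j(\hat\epsilon)-\lambda_j\hat z-g\|_{L^2}\to0 .$$
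Therefore $D_j\to D$ in probability, $v_j\to v$ and $\mu_j\to\mu$. By (A.5), $E\hat z^2=\mu^2\eta+\bar\tau\gamma^2$, so $\gamma_j\to\gamma$. Thus $\omega_j,g_j,\xi_j,\theta_j$ all converge in $L^2$. ∎

**Proof of Theorem 3:** (a) For fixed $M$, the probabilities (3.1) converge to constants, and these vanish when $c_j\le0$. The selected index is therefore asymptotically independent of the data. By Theorem 1, the studentized statistic converges to $N(0,1)$.

Its law depends on $(\Sigma,\beta)$ only through $\eta$. The convergence holds along every convergent sequence in the weakly compact set
$$\mathcal K_M=\Big\{(\eta,F):\ M^{-1}\le\eta\le M,\ \ \nu_4-\sigma^4\ge M^{-1},\ \ \int t^8dF\le M\Big\},$$
so it is uniform on $\mathcal K_M$. Let $M_n\to\infty$ slowly enough that the Kolmogorov distance is at most $1/M_n$ on $\mathcal K_{M_n}$. Every sequence satisfying Condition A eventually lies in these sets.

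(b) Fix $j$ with $c_j>0$, and $\delta>0$. Since all $\hat c_i\le1$, the probability given the data that $\hat V_{(M_n)}>\hat V_j+\delta$ is at most $M_ne^{-M_n\delta}/\hat c_j$. We may thus take
$$V_0=\inf\{V(\psi_j,\lambda_j):c_j>0\}.$$
By Lemma A.5, $V_0$ is at most the variance of any working pair with $c>0$ and $\psi'$ constant outside a compact set. The choice $\psi(t)=t-m$ gives $\xi=\epsilon_0$ and $V=V_{\rm OLS}$.

For strict inequality, take $\lambda=1$ and $\psi(t)=t-m+\delta\phi(t)$ with $\phi\in C_c^\infty$. At $\delta=0$ we have $0<c<1$, and $\hat\epsilon$ is an increasing affine function of $R$. Write $\phi(\hat\epsilon)=\phi_0(R)$ there. By (A.7), $E\xi'=0$ and Lemma A.5,
$$\xi=\epsilon_0+\delta\xi_1+o_{L^2}(\delta),\qquad\xi_1=\phi_0(R)-(R-m)E\phi_0'(R).$$
Also $\mathrm{Var}(\theta)=O(\delta^2)$. Substitution in (2.4) yields
$$V=V_{\rm OLS}+8\delta(d+ct_2)(\eta t_1+sd)E(\epsilon_0\xi_1)+o(\delta),$$
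$$E(\epsilon_0\xi_1)=E\{(R-m)\phi_0(R)\}-\mathrm{Var}(R)E\phi_0'(R).$$
If $t_1t_2\le0$, the factors $d+ct_2$ and $\eta t_1+sd$ are nonzero. If $F$ is not Gaussian, neither is $R$, so $E(\epsilon_0\xi_1)\ne0$ for some $\phi$. A small $\delta$ of the appropriate sign gives $V<V_{\rm OLS}$.

(c) Take smooth cutoffs $0\le\phi_j\le1$ that are compactly supported in the domain of $\psi_*$ and equal one on intervals exhausting it. Define $\psi_j$ by $\psi_j'=-l+(\psi_*'+l)\phi_j$, with $\psi_j=\psi_*$ at one fixed point. These pairs, with $\lambda_j=\lambda_*$, satisfy the conditions of Lemma A.5 by dominated convergence. Hence $V_0\le V_*$.

By (a) and (b), the limiting risk is at most $EL(V_*^{1/2}G)$ along every sequence of parameters converging to $(\eta,F)$. A diagonal argument gives the upper bound over shrinking neighborhoods. Theorem 2 gives the reverse inequality. ∎

### A.4 Proof of Theorem 2

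We first reduce to smooth errors. Replacing $F$ by $F*N(0,\delta')$ replaces $J(x)$ by $J(x+\delta')$. As $\delta'\to0$, these laws converge to $F$ in $\mathcal W_8$, and their values of $V_*$ converge by the strict monotonicity in (A.11). Their log-densities have second derivative in $[-1/\delta',\,l/(1-l\delta')]$.

We may therefore assume that $f$ is smooth and positive, and that $f$ and $f'$ are bounded. We may also assume that $\ell=\log f$ satisfies $-C\le\ell''\le l<\tau/\eta$ and that $\ell'(\epsilon)$ has all moments.

Use the scalar variables from the proof of Lemma 2, with $\lambda=\tau/\eta$. Put
$$r=\eta/\bar\tau,\qquad Q=r-v,\qquad\text{so that}\quad1/v=1/s+1/r,\quad\omega=(Q/r)\Omega .$$
In this section a bar on a random variable denotes $E(\cdot\mid Y,\Omega)$. Write $\dot z=z-\bar z$ and $[\varphi,\chi]=E\,\mathrm{Cov}(\varphi,\chi\mid Y,\Omega)$, and define
$$K=N/s-z/r,\qquad A=NK-1,\qquad B=-zK-\bar\tau .$$

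We shall need the inequality
$$E\bar A^2<2\tau .\tag{A.12}$$
To prove it, note that $K=\Omega/s-z/v$, so $s\,\partial_\Omega\bar K=1-\theta$ and $\bar A=\bar N\bar K-s\,\partial_\Omega\bar K$. The log-density of $\Omega$ given $Y$ has derivative $-\bar N/s$, and $\partial_\Omega\bar N=1-\Lambda/s$. Integration by parts gives
$$E\bar A^2=E(1-\theta)^2+sE\{(1-\Lambda/s)\bar K^2\}.$$
The first term is less than $E(1-\theta)=\tau$. The second is at most $sE\bar K^2=s(EK^2-E\Lambda/v^2)=\tau$.

**The submodels.** In the finite-sample constructions below, $\lambda$ and $r$ are computed with $p/n$ in place of $\tau$. Let $b$ be uniform on the sphere $\|b\|^2=r$. Fix $\varrho_1,\varrho_2\in\mathbb R$ and $h_0\in C_c^\infty$ with $Eh_0(\epsilon)=0$. For small $t$, generate the observations as follows.

- The component of $X_i$ orthogonal to $b$ is standard normal.
- Independently, $z_i=X_i^Tb\sim N(0,\eta e^{2t\varrho_1})$.
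- The coefficient is $\beta=e^{t\varrho_2}b$, and the error density is $f(1+th_0)$.

Let $\mathbb P_t$ be the resulting law of the data, with $b$ integrated out. At $t=0$ the design covariance is $(I+\lambda bb^T)^{-1}$, which has a single eigenvalue $1-p/n$ in the direction of the signal. If $b$ were observed, the score of one observation would be
$$h(Y,z)=\varrho_1(z^2/\eta-1)-\varrho_2z\ell'(\epsilon)+h_0(\epsilon).\tag{A.13}$$

**Proposition A.1.** *The experiments $(\mathbb P_{t/\sqrt n})_{t\in\mathbb R}$ are locally asymptotically normal with information*
$$\mathcal I(h)=E\bar h^2+\frac{\{E(\bar A\bar h)\}^2}{2\tau-E\bar A^2}.$$

The proposition is proved in Section A.5.

**Proof of Theorem 2:** Let $q=EW^2=c\eta$, and
$$\mathcal T=L_0^2(R)\oplus\mathrm{span}\{W\Psi(R),\,W^2-q\}.$$
The variables $\bar h_0=E\{h_0(\epsilon)\mid R\}$ are dense in $L_0^2(R)$, by completeness of the Gaussian location family. Modulo $L^2_0(R)$, the other two scores in (A.13) have conditional means $(W^2-q+2xW\Psi)/\eta$ and $W\Psi$. Thus the $\bar h$ are dense in $\mathcal T$. Also $\bar A\in\mathcal T$, because $A$ is a centered quadratic form in $(W,u)$.

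Consider
$$g^\circ=t_1(Y-m)^2-d\,(Y-m-\Omega)^2 .$$
The derivative of the target along the submodel is $\dot\vartheta(h)=E(g^\circ h)$, and direct calculation gives $E(g^\circ A)=-2sd$. Write $R_0=R-m$. Then
$$g^\circ=t_2R_0^2+2(t_2+d/c)WR_0+\{t_2+d(\eta-s)/q\}W^2 .$$
Its projection $g_*$ onto $\mathcal T$ is obtained by centering and replacing $WR_0$ with $W\Psi/J$. Since $1/J=x+\sigma_*^2$,
$$Eg_*^2=t_2^2(\nu_4-\sigma^4+4\sigma^2x+2x^2)+4q(x+\sigma_*^2)(t_2+d/c)^2+2\{t_2q+d(\eta-s)\}^2 .$$
Use $q=\eta-x$, $q/c^2=\eta+s$, $qs=\eta x$, $(\eta+s)x=\eta s$ and $\sigma_*^2=ks$. Comparing the coefficients of $t_2^2$, $t_2d$ and $d^2$ gives
$$Eg_*^2-2s^2d^2/\tau=V_* .$$

Choose scores with $\bar h\to g_*+(sd/\tau)\bar A$ in $L^2$. Since $E(g_*\bar A)=-2sd$, both $\dot\vartheta(h)=E(g_*\bar h)$ and $\mathcal I(h)$ converge to $V_*$.

For each fixed $h$, the Hájek–Le Cam theorem [28, Theorem 3.11.5] bounds the local asymptotic minimax risk below by $EL(|\dot\vartheta(h)|\,\mathcal I(h)^{-1/2}G)$. The target does not depend on the direction of $b$, so a risk under $\mathbb P_{t/\sqrt n}$ is an average of risks at fixed parameters. For large $n$ these parameters lie in $\mathcal N_\delta$ and obey the spectral restriction. Passing to the limit along the chosen scores proves the theorem. ∎

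### A.5 Proof of Proposition A.1

We first release the constraint on $\|b\|$, which makes the posterior log-concave. Let $\mathbb G$ be the law of $(b,X,Y)$ with density proportional to
$$\prod_ie^{-\|X_i\|^2/2}\,w(Y_i,z_i),\qquad z_i=X_i^Tb,\qquad w(y,z)=e^{-\lambda z^2/2}f(y-z).$$
Given $b$, the rows are i.i.d. $N(0,(I+\lambda bb^T)^{-1})$ and the errors have density $f$. Moreover, $\lambda\|b\|^2$ is a ratio of independent $\chi_p^2$ and $\chi^2_{n-p}$ variables. Conditioning on $\|b\|^2=r$ gives the model $\mathbb P_0$.

Write $\langle\cdot\rangle$ for posterior expectation under $\mathbb G$. Put $b_*=\langle b\rangle$, $\ell_w=\partial_z\log w$ and
$$\Xi_0=\frac1{\sqrt n}\sum_ih(Y_i,z_i),\qquad\Xi_2=\frac{\sqrt n(\|b\|^2-r)}{2r},\qquad\Xi_1=\frac{Q\,\Xi_2-\sqrt n\,b_*^T(b-b_*)}v .$$
The posterior potential has Hessian at least $(\lambda-l)X^TX$. The Brascamp–Lieb inequality [2] gives
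$$\mathrm{Var}\Big(\sum_i\varphi_i(z_i)\,\Big|\,X,Y\Big)\le C\sum_i\langle\varphi_i'(z_i)^2\rangle,\tag{A.14}$$
where the $\varphi_i$ may depend on the data. It also gives a Poincaré inequality in $b$ with constant $C\|(X^TX)^{-1}\|$. The three variables $\Xi_j$ are bounded in $L^2$, and $\Xi_2$ has a nondegenerate normal limit.

Define
$$\mathbf M=\begin{pmatrix}E\bar A^2-2\tau&E(\bar A\bar B)\\E(\bar A\bar B)&E\bar B^2+2\tau\bar\tau\end{pmatrix},\qquad\mathbf d_\kappa=\begin{pmatrix}[A,h]\\ [B,h]+\kappa\end{pmatrix}.$$
By (A.12), $\mathbf M_{11}<0<\mathbf M_{22}$. So $\mathbf M$ is invertible and $(\mathbf M^{-1})_{22}>0$.

**Lemma A.6.** *Let $\Xi=\Xi_0+\kappa\Xi_2$. The posterior law of $\Xi-\langle\Xi\rangle$ converges weakly, in $\mathbb G$-probability, to $N(0,\mathcal V_\kappa)$, where $\mathcal V_\kappa=[h,h]+\mathbf d_\kappa^T\mathbf M^{-1}\mathbf d_\kappa$.*

*Proof: Step 1: leaving out one observation.* Let $\mathcal F'$ be generated by observations $2,\dots,n$. Let $\langle\cdot\rangle'$ refer to the measure on $b$ proportional to $\prod_{i\ge2}w(Y_i,z_i)$. Put
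$$b_*'=\langle b\rangle',\qquad Q'=\|b_*'\|^2,\qquad v'=\langle\|b-b_*'\|^2\rangle',\qquad\omega_1=X_1^Tb_*' .$$
The law of $(b,\mathcal F')$ has bounded density with respect to the $(n-1)$-observation version of $\mathbb G$, so $Q'+v'\to r$ in probability. Hence there is an event $\mathcal E'\in\mathcal F'$, with probability tending to one, on which $Q'+v'\le2r$ and the primed measure is $c_0n$-strongly log-concave.

On $\mathcal E'$, the conditional law of $(b,X_1,Y_1)$ given $\mathcal F'$ has bounded density with respect to the product of the primed measure, $N(0,I)$ and Lebesgue measure. The transport and logarithmic Sobolev inequalities [2] give
$$\|b_*-b_*'\|\le Cn^{-1}\|X_1\|\,\langle\ell_w(Y_1,z_1)^2\rangle^{1/2}=O_P(n^{-1/2}).\tag{A.15}$$
Given $(b,\mathcal F')$, we have exactly
$$z_1\sim N\Big(0,\frac{\|b\|^2}{1+\lambda\|b\|^2}\Big),\qquad\omega_1\mid z_1\sim N\Big(\frac{b^Tb_*'}{\|b\|^2}z_1,\ Q'-\frac{(b^Tb_*')^2}{\|b\|^2}\Big).\tag{A.16}$$

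Let $\varphi(y,\omega,z)$ be bounded and uniformly Lipschitz in $z$. Write $\varphi^{v'}(y,\omega)$ for its mean under the law proportional to $w(y,z)N(dz;\omega,v')$. Let $Z'$ be a function of $(b,\mathcal F')$ with $|Z'|\le1$. We claim that for fixed $L_0$, on $\mathcal E'\cap\{|Y_1|,|\omega_1|\le L_0\}$,
$$\langle Z'\varphi(Y_1,\omega_1,z_1)\rangle=\langle Z'\rangle'\,\varphi^{v'}(Y_1,\omega_1)+O_{L^2}(n^{-1/2}).\tag{A.17}$$

The left side is $\langle Z'w\varphi\rangle'/\langle w\rangle'$. By the density bound, it suffices to treat numerator and denominator for fixed $Y_1$ and standard normal $X_1$. Write $z_1=\omega_1+X_1^T(b-b_*')$. We make three replacements, each of which costs $O_{L^2}(n^{-1/2})$ by the primed Poincaré inequality.

1. In the term $X_1^T(b-b_*')$, resample the component of $X_1$ along $b_*'$. The resulting Gaussian vector is independent of $\omega_1$.
2. Integrate out that vector. The primed averages are $Cn^{-1/2}$-Lipschitz functions of it, so Gaussian concentration applies.
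3. In the resulting Gaussian integral, replace $\|b-b_*'\|$ by $\sqrt{v'}$.

The approximating denominator is bounded below, and the original ratio is bounded. This proves (A.17). For $\varphi=z$, $\ell_w$ or $z\ell_w$, the function $w\varphi$ is still Lipschitz, so (A.17) holds with error $o_P(1)$.

*Step 2: $v'\to v$.* For $v_0\in[0,r]$, let $\Upsilon(v_0)$ be the left side of (A.11) minus $\bar\tau$, evaluated at $1/x=1/v_0+\lambda$. Extend $\Upsilon$ as a constant beyond $r$. It is bounded and continuous, and vanishes only at $v$.

Integration by parts in the posterior gives
$$p=-\sum_i\mathrm{Cov}\{z_i,\ell_w(Y_i,z_i)\mid X,Y\}.\tag{A.18}$$
The summands are bounded in $L^2$. By Step 1, the first equals, up to $o_P(1)$, its counterpart under the law proportional to $w(Y_1,z)N(dz;\omega_1,v')$. That counterpart is $1-\mathrm{Var}(z)/v'\in[0,1]$, and it extends continuously to $v'=0$.

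Since $\|b\|^2\to r$ and $b^Tb_*'-Q'\to0$, (A.16) shows that its mean given $(b,\mathcal F')$ is $\tau-\Upsilon(v')+o_P(1)$. By (A.15), $\langle\|b-b_*\|^2\rangle=v'+o_P(1)$. Multiply (A.18) by $\Upsilon(\langle\|b-b_*\|^2\rangle)/n$, take expectations, and use exchangeability. This gives $E\Upsilon(v')^2\to0$.

Thus $(Q',v')\to(Q,v)$ in probability. Shrink $\mathcal E'$ so that this convergence is uniform on it.

*Step 3: a second-order identity.* Fix $t\in\mathbb R$ and let $Z=e^{\mathrm it\Xi}$. Let $\Pi$ be a finite product of variables $\langle e^{\mathrm it'\Xi}\rangle$ with fixed values of $t'$. Put
$$T=\Pi(Z-\langle Z\rangle),\qquad a_0=\mathrm itE(\Pi Z),\qquad a_j=E(\Xi_jT)\ \ (j=1,2),$$
and $\chi=a_0h+a_1A+a_2B$. Note that $\langle T\rangle=0$. We show that
$$E\Big(T\,n^{-1/2}\sum_i\varphi_i\Big)=[\varphi,\chi]+o(1).\tag{A.19}$$

First let $\varphi$ be as in (A.17) and supported in $|y|,|\omega|\le L_0$. Take $\varphi_1=1_{\mathcal E'}\varphi(Y_1,\omega_1,z_1)$, and define the other $\varphi_i$ symmetrically. The left side of (A.19) is $\sqrt nE(\tilde\varphi T)$, where $\tilde\varphi=1_{\mathcal E'}(\varphi-\varphi^{v'})$.

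Define $Z',\Pi',T'$ by deleting the first summand of $\Xi_0$ and using primed averages. Then
$$T=T'+\Pi(Z-Z')+(\Pi-\Pi')Z'-(\Pi\langle Z\rangle-\Pi'\langle Z'\rangle').$$
On the event in (A.17), each of $\Pi-\Pi'$, $\langle Z\rangle-\langle Z'\rangle'$, $\langle\tilde\varphi Z'\rangle$ and $\langle\tilde\varphi\rangle$ is $O_{L^2}(n^{-1/2})$. Conditioning on the data shows that the last two terms of $T$ contribute $O(n^{-1/2})$ to $\sqrt nE(\tilde\varphi T)$. By (A.16), the second term contributes
$$\mathrm itE\{\tilde\varphi\,h(Y_1,z_1)\Pi'Z'\}+o(1)=a_0[\varphi,h]+o(1).$$

For the term $T'$, condition on $(b,\mathcal F')$. The mean of $\tilde\varphi$ under (A.16) is exactly zero when $(\|b\|^2,b^Tb_*')=(Q'+v',Q')$. Write the deviations from this point as
$$n^{-1/2}\big(2r\,\Xi_2',\ Q\,\Xi_2'-v\,\Xi_1'\big).$$
Both $\Xi_j'$ are bounded in $L^2$ on $\mathcal E'$.

In (A.16), consider the logarithms of the standard deviation of $z_1$, the slope, and the conditional standard deviation. At the limiting point, their first-order changes are $n^{-1/2}$ times
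$$\bar\tau\,\Xi_2',\qquad-\Xi_2'-s\,\Xi_1'/r,\qquad\Xi_1' .$$
The corresponding scores are $z^2/\eta-1$, $zN/s$ and $N^2/s-1$. They combine to $A\Xi_1'+B\Xi_2'$. Since $\tilde\varphi$ is bounded, Taylor's formula gives, on $\mathcal E'$,
$$\sqrt nE(\tilde\varphi\mid b,\mathcal F')=[\varphi,A]\Xi_1'+[\varphi,B]\Xi_2'+o_{L^1}(1).$$

Now $T-T'\to0$ boundedly in probability. By (A.15), the posterior variance of $\Xi_j-\Xi_j'$ tends to zero in probability. Hence $E(1_{\mathcal E'}\Xi_j'T')=a_j+o(1)$, which proves (A.19) for these $\varphi$.

The identity extends to $\varphi=h$, $z\ell_w$ and $\dot z\ell_w$, where $\dot z_i=z_i-\langle z_i\rangle$. To see this, replace $\langle z_i\rangle$ by its scalar approximation from Step 1. Multiply by a smooth cutoff in $z/L_0$ and by the indicators used above. The mean squared $z$-derivative of the difference tends to zero as $n\to\infty$ and then $L_0\to\infty$. By (A.14) and $\langle T\rangle=0$, so does its contribution to the left side of (A.19). The right side converges by scalar $L^2$ convergence.

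*Step 4: solving for $a_1,a_2$.* Equations in this step hold up to $o(1)$, and $h'=\partial_zh$. Integrate by parts in the posterior against $T$, along the fields $b$ and $b-b_*$. By exchangeability and (A.16), the averages of $z_ih_i'$ and $\dot z_ih_i'$ may be replaced by their scalar means when tested against $\Pi Z$. With (A.19), we obtain
$$[z\ell_w,\chi]=-a_0\{E(zh')+\kappa\},\qquad[\dot z\ell_w,\chi]=-a_0\{[z,h']+\kappa v/r\}.\tag{A.20}$$

We evaluate the left sides in the scalar model, taking $\partial_z$ at fixed $(Y,\Omega)$. The conditional log-density of $z$ has derivative $\ell_w+K$. Therefore
$$[z\ell_w,\chi]=[B,\chi]-E(z\,\partial_z\chi)=[B,\chi]-a_0E(zh')-\bar\tau a_1-(\bar\tau+\eta/v)a_2,$$
$$[\dot z\ell_w,\chi]=-[\dot zK,\chi]-[z,\partial_z\chi].$$
In the second line, write $K=N/v-\Omega/r$. Modulo functions of $(Y,\Omega)$, we have $\dot z\,\Omega=v(B-A)$. Stein's identity in $N$, applied to $\mathrm{Cov}(z,\chi\mid Y,\Omega)$, gives $[\dot zN,\chi]=s[z,\partial_\Omega\chi]$.

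The operator $\mathcal D=\partial_z+(s/v)\partial_\Omega$ satisfies $\mathcal DA=sK/r$ and $\mathcal DB=-K$. Also $[z,K]=-\bar\tau$. Hence
$$[\dot z\ell_w,\chi]=\frac vr[B-A,\chi]-[z,\mathcal D\chi]=\frac vr[B-A,\chi]-a_0[z,h']+\bar\tau\Big(\frac sra_1-a_2\Big).$$
Thus (A.20) is equivalent to
$$[A,\chi]=\bar\tau(1+s/v)a_1+\bar\tau a_2,\qquad[B,\chi]+\kappa a_0=\bar\tau a_1+(\bar\tau+\eta/v)a_2 .$$
Gaussian moments give
$$EA^2=\bar\tau(1+s/v)+2\tau,\qquad E(AB)=\bar\tau,\qquad EB^2=\bar\tau+\eta/v-2\tau\bar\tau .$$
The system is therefore $\mathbf M(a_1,a_2)^T=a_0\mathbf d_\kappa$. Applying (A.19) with $\varphi=h$ yields
$$E\big[\Pi\{\langle(\Xi-\langle\Xi\rangle)Z\rangle-\mathrm it\mathcal V_\kappa\langle Z\rangle\}\big]\to0 .$$

The posterior laws of $\Xi$ are tight, with bounded expected second moments, so this relation passes to any subsequential limit. The variables $\Pi$ are closed under products and generate the $\sigma$-field of the limiting random law. The expression in braces therefore vanishes almost surely in the limit, for all rational $t$ and then for all $t$. This is the differential equation for a Gaussian characteristic function with variance $\mathcal V_\kappa$. ∎

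**Proof of Proposition A.1:** By Lemma A.6, the centered posterior law of $(\Xi_0,\Xi_2)$ has a fixed Gaussian limit. In this limit $\Xi_2$ has variance $(\mathbf M^{-1})_{22}>0$. Let $\kappa_0$ minimize $\mathcal V_\kappa$, and put $S_n=\langle\Xi_0+\kappa_0\Xi_2\rangle$.

Under the Gaussian approximation, the law of $\Xi_0$ given $\Xi_2=y$ is $N(S_n-\kappa_0y,\mathcal V)$, where
$$\mathcal V=\min_\kappa\mathcal V_\kappa=[h,h]+[A,h]^2/\mathbf M_{11}=Eh^2-\mathcal I(h).$$
The last equality uses $E(A\mid z,\epsilon)=0$.

We transfer this statement to the spherical model. Conditionally on $|\Xi_2|\le\delta$, the $\mathbb G$-law of $(b/\|b\|,X,Y)$ is within $O(\delta)$ of the spherical law in total variation. Indeed, given the direction of $b$, the two laws belong to a regular i.i.d. family, at parameter distance $O(\delta/\sqrt n)$. Rescaling $b$ to the sphere changes $\Xi_0$ by $O(\delta)$ in $L^1$.

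The event $|\Xi_2|\le\delta$ has positive limiting probability. So for bounded Lipschitz $\phi$ and any statistics $U_n$ with $|U_n|\le1$, Lemma A.6 gives, in the spherical model,
$$\limsup_n\Big|E\Big[U_n\Big\{\phi(\Xi_0)-\int\phi\,dN(S_n,\mathcal V)\Big\}\Big]\Big|\le C\delta .$$
Let $\delta\to0$, and take $U_n$ to be the sign of the conditional mean of the braces. It follows that, given the data, $\Xi_0$ is asymptotically $N(S_n,\mathcal V)$. Unconditionally, $\Xi_0\xrightarrow{\mathcal D}N(0,Eh^2)$. Comparing characteristic functions gives $S_n\xrightarrow{\mathcal D}N(0,\mathcal I(h))$.

With $b$ observed, the likelihood ratio is $\exp\{t\,\Xi_0-t^2Eh^2/2+o_P(1)\}$. It is uniformly integrable, since it and its limit both have mean one. Taking its conditional expectation given the data, we obtain
$$\frac{d\mathbb P_{t/\sqrt n}}{d\mathbb P_0}=\exp\Big\{tS_n-\frac{t^2}2\mathcal I(h)\Big\}+o_P(1).\qquad∎$$
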